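\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,mathtools,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\f}{\mathfrak f}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\sA}{\mathsf A}
\newcommand{\sa}{\mathsf a}
\newcommand{\sT}{\mathsf T}
\newcommand{\tO}{\widetilde O}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{The essential singularity of the directed polymer free energy in dimension three and higher}
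\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\f(\beta)$ be the free energy of the directed polymer on $\Z^d$, $d\ge3$, in an i.i.d.\ environment with all exponential moments, and suppose that the critical point $\beta_c$ is finite. We prove that there is $\fc\in(0,\infty)$ such that
$$\f(\beta)=-\exp\left(-\frac{\fc+o(1)}{\sqrt{\beta-\beta_c}}\right)\qquad\text{as }\beta\downarrow\beta_c .$$
This establishes a conjecture of Lacoin in a sharper form, and shows that its exponent is $1/2$ for every $d\ge 3$. We also prove that the moment of order $1+2/d$ of the critical partition function grows logarithmically, and we compute its near-critical scaling function.
\end{abstract}

\maketitle

\section{Introduction}

Near a continuous phase transition, the singular part of the free energy usually behaves like a power of the distance to the critical point. Some systems, notably those of Berezinskii--Kosterlitz--Thouless type, have an essential singularity instead. Lacoin \cite{L25} showed that no power law describes the localization transition of the directed polymer in dimension $d\ge3$. In this paper we determine the singularity.

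\subsection{The model and its free energy}
Let $X$ be the simple random walk on $\Z^d$, $d\ge3$, started from the origin, with law $P$. Let $(\omega_{n,x})$ be i.i.d.\ with law $\bbP$, and assume that $\lambda(\beta):=\log\E[e^{\beta\omega_{1,0}}]$ is finite for all $\beta\in\R$. The weights and the normalized partition functions are
$$\zeta_{n,x}:=e^{\beta\omega_{n,x}-\lambda(\beta)},\qquad \hat W^\beta_n(x):=E\Big[\prod_{i=1}^n\zeta_{i,X_i}\ind_{\{X_n=x\}}\Big],\qquad W^\beta_n:=\sum_x\hat W^\beta_n(x).$$
The following two statements collect the facts about the transition on which our proof relies.

\begin{thmx}[\cite{B89,CSY03,CY06,IS88}]
The sequence $\E[\log W_n^\beta]$ is superadditive. The free energy $\f(\beta):=\lim_n\frac1n\E[\log W^\beta_n]$ vanishes for $0\le\beta\le\beta_c$ and is negative for $\beta>\beta_c$, for some $\beta_c\in(0,\infty]$. For small $\beta>0$ the martingale $(W_n^\beta)$ is bounded in $L^2$.
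\end{thmx}

We assume from now on that $\beta_c<\infty$, and we set $p:=1+2/d$.

\begin{thmx}[{\cite[Theorem 2.1]{JLtail}, \cite[Theorem 2.1 and Corollary 2.5]{JLgen}}]\label{tail}
The limit $W_\infty^{\beta_c}:=\lim_nW_n^{\beta_c}$ is almost surely positive, and there is $C$ such that for all $t\ge1$
$$C^{-1}t^{-p}\le\bbP(W^{\beta_c}_\infty\ge t)\le\bbP\big(\sup_nW^{\beta_c}_n\ge t\big)\le Ct^{-p}.$$
\end{thmx}

\subsection{Earlier work on criticality}
It is proved in \cite{L25} that $|\f(\beta_c+u)|$ is smaller than every power of $u$ as $u\downarrow0$. That paper conjectures that
\begin{equation}\label{conj}
|\f(\beta_c+u)|=\exp\big(-u^{-\gamma(d)+o(1)}\big)\quad\text{for some }\gamma(d)\in(0,\infty).
\end{equation}
To our knowledge, the best bounds to date are due to Junk and Lacoin. As reported in \cite[Theorem A(iii)]{BN26}, they read
$$\exp\big(-u^{-1+o(1)}\big)\le|\f(\beta_c+u)|\le\exp\big(-u^{-\frac{d+2}{10d}+o(1)}\big),$$
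the first being for Gaussian environments. For the critical moment, \cite{JLtail} proves that $\E[(W_n^{\beta_c})^p]$ diverges and is $O(n)$, and conjectures that it is $n^{o(1)}$. In dimension two, where $\beta_c=0$ and second moments are available, the free energy is known up to a constant factor \cite{BN26}.

\subsection{Our contribution}\label{heur}
We prove \eqref{conj} with $\gamma(d)=1/2$, and we show that $\sqrt u\log|\f(\beta_c+u)|$ converges.

The following heuristic picture guides the proof. At time scale $e^s$, the coarse-grained environment is almost constant apart from rare high peaks. Let $g(s,x)$ be the intensity of peaks of logarithmic height $x$, weighted by their $p$-th power. As $s$ grows, averaging lowers the peaks at unit speed, and two peaks which come within reach of each other add their heights. This suggests
$$\partial_sg=\partial_xg+g*g,\qquad x>0.$$
This is the equation of Derrida and Retaux \cite{DR14}, introduced for disordered pinning. They found its exponential solutions and predicted a square-root essential singularity. For their models, the prediction has been proved in a solvable case \cite{HMP20} and at the level of the exponent \cite{CDD21}. The transform $m=\int e^{\theta x}g\,\dd x$ solves a Riccati equation, as in Simon's inverse spectral theory \cite{S99}. Thus $Y=\exp(-\int m\,\dd s)$ solves the linear equation $Y''+\theta Y'=g(s,0)Y$.

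We prove that the reciprocal moments of $W_n^\beta$ satisfy this linear equation up to small errors. A Phragm\'en--Lindel\"of argument identifies all their scaling limits. An almost conserved Wronskian measures the distance to criticality, and convexity shows that it is asymptotically linear in $\beta-\beta_c$. No knowledge of the value of $\beta_c$ is needed.

Several tools come from earlier work. Erasing the disorder in a time slice to obtain a factorization is a main ingredient of the local limit theorems \cite{J,JLllt}. The point-to-point sums of Section \ref{secptp} are those of \cite{L25}. Section \ref{secfinal} uses size-biasing and coarse-grained fractional moments, as in \cite{JLgen,L10}.

\section{Results}

\subsection{Critical behavior of the free energy}

\begin{theorem}\label{main}
There is $\fc\in(0,\infty)$, depending on $d$ and on the law of $\omega$, such that
$$\lim_{u\downarrow0}\sqrt u\,\log|\f(\beta_c+u)|=-\fc .$$
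\end{theorem}

Near $\beta_c$, the upper and lower limits of the Ces\`aro mean of the end-point overlap are within constant factors of $|\f(\beta)|$ (see \cite{CSY03} and \cite[Theorem C]{L25}). They therefore have the same logarithmic asymptotics.

\subsection{Critical and near-critical moments}

\begin{theorem}\label{moments}
There are $\kappa,\fc\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[(i)] As $n\to\infty$, $\E[(W_n^{\beta_c})^{p}]\sim(2\kappa)^{-1}\log n$.
\item[(ii)] Let $t\in(0,\fc)$ and $\theta\in\R$. If $u\downarrow0$ and $\sqrt u\log n\to t$, then, with $1/0=\infty$,
$$\sqrt u\;\E\Big[(W_n^{\beta_c+u})^{p+\frac2d\theta\sqrt u}\Big]\longrightarrow\frac1{\kappa\left(\frac{2\pi}{\fc}\cot\frac{\pi t}{\fc}-\theta\right)_+}.$$
\end{itemize}
\end{theorem}

The constant $\fc$ is the same in both theorems.

\subsection{Open questions}
Our argument gives no formula for $\fc$ and no rate of convergence. It also leaves open the behavior of $W_n^{\beta_c+u}$ when $n$ is of order $1/|\f(\beta_c+u)|$.

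\subsection{Organization of the paper}
Section \ref{secmom} contains general moment estimates. In Section \ref{secrg} we derive the approximate differential equation. Section \ref{seccrit} gives the order of the critical moment and Section \ref{seclim} identifies the scaling limits. Theorems \ref{moments} and \ref{main} are proved in Sections \ref{secbeta} and \ref{secfinal}.

\subsection{Notation}
Fix $\beta_0\in(0,\beta_c)$ such that $(W_n^{\beta_0})$ is bounded in $L^2$. Unless stated otherwise, $\beta\in[\beta_0,2\beta_c]$ and $|\theta|\le1/8$, and the constants $c,C$ and those in $\asymp$ are uniform in these parameters. We often omit $\beta$ and $\theta$. We write
$$q:=p+\tfrac2d\theta\in(1,2),\qquad M_n(\theta):=\E[W_n^q],\qquad Y(s,\theta):=1/M_{\lfloor e^s\rfloor}(\theta),\qquad\cL:=-\log Y.$$
Note that $d(q-1)/2=1+\theta$. Since $M_n\le M_{n+1}\le CM_n$, the function $Y(\cdot,\theta)$ is nonincreasing and its jumps are by bounded factors.

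The norms of $L^q(\bbP)$ and $\ell^q(\Z^d)$ are $\|\cdot\|_q$ and $|\cdot|_q$, and $|x|$ is the sup norm of a point. We set $P_n(x):=P(X_n=x)$, $\xi_z:=\zeta_z-1$ and $W_n^*:=\max_{i\le n}W_i$. A point of $\Z^d$ or $\Z^{1+d}$ is \emph{even} if the sum of its coordinates is even.

To \emph{erase} the disorder on a set means to replace its weights by $1$. This amounts to taking a conditional expectation, so it does not increase $L^q$ norms. We let $V_{n,n'}$ be $W_{n'}$ with the disorder erased up to time $n$.

\section{Moment estimates}\label{secmom}

\subsection{Elementary inequalities}
For $a>0$ and $y\ge-a$, let
\begin{equation}\label{defB}
B(a,y)=B_q(a,y):=(a+y)^q-a^q-qa^{q-1}y=q(q-1)y^2\int_0^1(1-t)(a+ty)^{q-2}\dd t .
\end{equation}
Set also $F(y,a):=y^2a^{q-2}$ and $\phi(a,y):=\min(|y|^q,F(y,a))$. The function $B$ is convex and nonincreasing in $a$, and $B\asymp\phi$. Since $|\partial_yB|\le C\phi/|y|$, distinguishing whether $|y-y'|\le\eta|y|$ gives
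\begin{equation}\label{stab}
|B(a,y)-B(a,y')|\le C\eta\,\phi(a,y)+C\eta^{-1}\phi(a,y-y'),\qquad\eta\in(0,1].
\end{equation}
We also have
\begin{equation}\label{dq}
\big|\partial_q\log(-\partial_aB(a,y))\big|\le C+|\log a|\qquad(y\neq0).
\end{equation}
Indeed, by homogeneity we may take $a=1$. The mean of $|\log(1+ty)|$ for the weight $(1-t)(1+ty)^{q-3}\dd t$ is then bounded uniformly in $y\ge-1$, because $-2<q-3<-1$.

H\"older's inequality gives, for random variables $Z_1$ and $Z_2\ge0$,
\begin{equation}\label{holF}
\E[F(Z_1,Z_2)]\ge F(\|Z_1\|_q,\|Z_2\|_q).
\end{equation}
Let $Z$ be a nonnegative function of the weights which is affine in each of them, and write $\partial_zZ:=\partial Z/\partial\zeta_z$. If $Z'$ is obtained by erasing the disorder on $R$, then
\begin{equation}\label{erase}
c\|Z-Z'\|_q^2\|Z\|_q^{q-2}\le\E[Z^q]-\E[Z'^q]=\E[B(Z',Z-Z')]\le C\sum_{z\in R}\E|\partial_zZ|^q .
\end{equation}
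The first inequality (compare \cite[Lemma 7.1]{L25}) follows from \eqref{holF} and $B(Z',Z-Z')\ge cF(Z-Z',Z+Z')$. For the last, use $B(a,y)\le C|y|^q$, reveal the sites of $R$ one at a time, and apply the inequality $\E|\sum\delta_i|^q\le2\sum\E|\delta_i|^q$ for martingale differences \cite{vBE}.

Finally, let $\mu$ be a probability on $\Z^d$, $\Upsilon:=\sum_x\mu(x)\zeta_{1,x}$ and $I:=|\mu|_2^2$. From $\E(\Upsilon-1)^2\asymp I$, $\E(\Upsilon-1)^4\le CI^2$, $\E\Upsilon^{-2}\le C$ and Taylor's formula we get, as in \cite{CSY03},
\begin{equation}\label{onestep}
\E\Upsilon^q-1\asymp I,\qquad1-\E\Upsilon^{1/2}\asymp I,\qquad\E|\Upsilon-1|^3\le CI,\qquad-\E\log\Upsilon\le CI.
\end{equation}
With $I_i:=|P_1*\hat W_{i-1}|_2^2/W_{i-1}^2$, this and Doob's inequality yield
\begin{equation}\label{doob}
\E[(W_n^*)^q]+\sum_{i\le n}\E[W_{i-1}^qI_i]\le CM_n .
\end{equation}

\subsection{Regularity in the exponent}

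\begin{lemma}\label{lip}
For $|\theta|\le1/4$ we have $-C\le\partial_\theta Y\le0$. Consequently, for $|\theta|\le1/8$ and every nonnegative function $g$ of the path,
\begin{equation}\label{holder}
\Big\|E\Big[g(X)\prod_{i\le n}\zeta_{i,X_i}\Big]\Big\|_q\le CM_n\|g\|_{L^{CM_n}(P)} .
\end{equation}
\end{lemma}

\begin{proof}
The estimates above remain valid for $|\theta|\le 1/4$. The moment is nondecreasing in $q\ge 1$ since $\E W_n=1$. Let $\tau_j:=\inf\{i\ge0:W_i\ge e^j\}$. By the Markov property and Jensen's inequality,
$$\E[W_n^q\log W_n]\le\sum_{j\ge0}\E[W_n^q;\tau_j\le n]\le M_n\sum_{j\ge0}\E[W_{\tau_j}^q;\tau_j\le n].$$
The terms with $W_{\tau_j}\le2e^j$ contribute at most $C\E(W_n^*)^q$ to the last sum. For the others, $\Upsilon_i:=W_i/W_{i-1}>2$ at $i=\tau_j$, and at most $1+\log\Upsilon_i$ indices $j$ have $\tau_j=i$. They contribute at most $C\sum_{i\le n}\E[W_{i-1}^q|\Upsilon_i-1|^3]$. By \eqref{onestep} and \eqref{doob}, $\partial_\theta M_n\le CM_n^2$, which is the first claim.

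In particular $M_n(\theta+c/M_n)\le2M_n(\theta)$. Two applications of H\"older's inequality bound the $q$-th power of the left side of \eqref{holder} by $E[g^l]^{q/l}\,\E[W_n^{q(l-1)/(l-q)}]^{1-q/l}$. Take $l=CM_n$.
\end{proof}

\subsection{Point-to-point moments}\label{secptp}
Let $\cK(n):=\E|\hat W_n|_q^q$ and $J_N:=\sum_{n=0}^N\cK(n)$.

\begin{lemma}\label{ptp}
For $1\le n\le N$ we have $\cK(n)\le C(M_NN^{|\theta|})^C/n$. Moreover, if $J_N\le c\sqrt N$, then
\begin{equation}\label{expo}
\sum_{n\le N}\sum_xe^{|x|/\sqrt N}\,\E[\hat W_n(x)^q]\le CJ_N .
\end{equation}
\end{lemma}

\begin{proof}
Write $M=M_N$ and fix $0\le j<n\le N$. We have $\hat W_i=P_i+\sum_{l\le i}P_{i-l}*g_l$, where $g_l(x)=\xi_{l,x}(P_1*\hat W_{l-1})(x)$. So the vector $(P_j*\hat W_i)_{1\le i\le n}$ of $\ell^2(\{1,\dots,n\}\times\Z^d)$ is the terminal value of a martingale indexed by $l$. Since $\sum_{i\ge j}P_{2i}(0)\le C(j+1)^{1-d/2}$, the square of its initial norm plus its predictable bracket is at most
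$$C(j+1)^{1-d/2}\Big(1+(W_n^*)^{2-q}\sum_{l\le n}W_{l-1}^qI_l\Big).$$
Let $\Gamma$ be the norm of this vector. Lenglart's inequality (as $q<2$), H\"older's inequality and \eqref{doob} give $\E\Gamma^q\le CM(j+1)^{(1-d/2)q/2}$. Using $|f|_q^q\le|f|_1^{2-q}|f|_2^{2q-2}$ and H\"older's inequality again,
\begin{equation}\label{kato}
\sum_{i=1}^n\E|P_j*\hat W_i|_q^q\le n^{2-q}\,\E[(W_n^*)^{2-q}\Gamma^{2q-2}]\le CM\Big(\frac n{j+1}\Big)^{2-q}N^{|\theta|}.
\end{equation}

If $T(x,y)$ is the matrix of point-to-point partition functions over at most $N$ steps, then $\E|fT|_q^q\le CM|f|_q^q$ for deterministic $f\ge0$. To see this, sum the inequality $(fT)(y)^q\le(\sum_xT(x,y))^{q-1}\sum_xf(x)^qT(x,y)$ over $y$, and use translation invariance and time reversal. Erasing the disorder at times in $(i,i+j]$, we deduce from \eqref{erase} that for $i+j\le n$
$$\cK(n)\le CM\,\E|P_j*\hat W_i|_q^q+C\sum_{l=i+1}^{i+j}\cK(l)\cK(n-l).$$
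Let $b:=\max_{n\le N}n\cK(n)$. We may assume that the maximum is attained at some $n\ge4$. Take $j=\lfloor\eta n\rfloor$ with $\eta\le1/4$, and average over $i\in[n/4,n/2]$. By \eqref{kato},
$$b\le CM^2N^{|\theta|}\eta^{q-2}+C\eta b^2 .$$
The choice $\eta=\min(1/4,1/(2Cb))$ gives $b^{q-1}\le C'M^2N^{|\theta|}$, which is the first claim.

For \eqref{expo}, tilt the steps of the walk by $\exp(\pm x_l/(q\sqrt N))$, for one coordinate $x_l$. The normalization over $N$ steps is bounded, so it suffices to show that the analogue $\tilde J_N$ of $J_N$ for the tilted walk is at most $CJ_N$. A tilted step is an ordinary step with probability $1-\eta$, where now $\eta=C/\sqrt N$, and is otherwise a \emph{special} step with some other law. By Jensen's inequality, conditioning on the times and values of the special steps before taking $q$-th moments gives an upper bound $\bar J$ for $\tilde J_N$. After translating the time slices, we may assume that the walk stays put at special steps.

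Erase the disorder at the special times, one at a time, in increasing order. By \eqref{erase}, a special time preceded by $l$ ordinary steps costs at most $C\cK(l)$ times the point-to-point sum for the remaining steps. On average, at most $\eta/(1-\eta)$ special times are preceded by exactly $l$ ordinary steps. Hence $\bar J\le(1-\eta)^{-1}(J_N+C\eta J_N\bar J)$, and the claim follows.
\end{proof}

\section{The renormalization equations}\label{secrg}

\subsection{The main statement}
Fix $\eps:=10^{-4}$. To each large $r$ we associate the integers
$$K:=2\lceil\exp(r^{2\eps})\rceil,\qquad j:=\lfloor e^r/K\rfloor,\qquad k:=Kj,\qquad L:=K\lfloor\sqrt k\rfloor,\qquad v:=L^d/2 .$$
The \emph{cell} of scale $r$ is the set of even sites of $[0,k]\times[0,L)^d$. Its \emph{core} $Q$ consists of its sites with time in $(j,k-j)$. Let $\Lambda$ be the set of the $v$ even points of $[0,L)^d$. For $y\in\Lambda$, let $1+\sigma(y)$ be the partition function of the walk run backward from $(k,y)$, with disorder on $Q$ only. Set
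\begin{equation}\label{defm}
\Xi:=\frac1v\sum_{y\in\Lambda}\sigma(y)\ge-1,\qquad m(r,\theta):=c_*\frac{v^{p-1}}k\,\E[B_q(1,\Xi)],\qquad c_*:=\lim_nn|P_n|_p^p .
\end{equation}
We use this definition of $m$ at the points $r_i:=i^6$ only, and make $m$ constant on each $[r_i,r_{i+1})$. Finally let $D:=Ym$.

\begin{proposition}\label{rg}
Let $\gamma=1/20$. For each $\beta$ there is a locally finite measure $\sA\ge0$, not depending on $\theta$, with the following property. Fix $H$. If $s$ is large enough (depending on $H$), $s'\in[s,2s]$, and
\begin{equation}\label{hyp}
|\theta|s\le H,\qquad Y(s')\ge e^{-s^\eps},\qquad Y(s-s^{1-\eps})\le HY(s'),
\end{equation}
then, with implied constants depending on $H$,
\begin{gather}
\cL(s')-\cL(s)=\int_s^{s'}m+O(s^{-\gamma}),\qquad Y(s)-Y(s')=\int_s^{s'}D+O(Y(s)s^{-\gamma}),\label{R1}\\
e^{\theta s'}D(s')-e^{\theta s}D(s)=-\int_{(s,s']}e^{\theta r}Y(r)\sA(\dd r)+O(Y(s)s^{-1-\gamma}).\label{R2}
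\end{gather}
If $\theta_1$ and $\theta_2$ both satisfy \eqref{hyp}, and we write $Y_l=Y(\cdot,\theta_l)$ and $D_l=D(\cdot,\theta_l)$, then $\Omega:=Y_1D_2-Y_2D_1$ satisfies
\begin{equation}\label{R3}
\Omega(s')-\Omega(s)=\int_s^{s'}(\theta_1Y_2D_1-\theta_2Y_1D_2)+O(Y_1(s)Y_2(s)s^{-1-\gamma}).
\end{equation}
\end{proposition}

Hypothesis \eqref{hyp} passes to subintervals. On longer intervals the errors can be summed over dyadic pieces. For $s_0\in(s,s']$, \eqref{R1} gives a point of $[s,s_0]$ at which $D\le2Y(s)/(s_0-s)$. Hence by \eqref{R2}
\begin{equation}\label{R4}
D(s')\le\frac{2Y(s)}{s_0-s}\max_{r\in[s,s_0]}e^{-\theta(s'-r)}+O(Y(s)s^{-1-\gamma}).
\end{equation}

In the rest of this section we write $S,S'$ for $s,s'$, we assume \eqref{hyp}, and constants may depend on $H$. Let $\ell:=S^{2\eps}$ and $M:=1/Y(S')$. A quantity is \emph{negligible} if it is $O(e^{-c\ell})$. For scales $r\in[S/3,S']$ we have $e^{\ell/2}\le K\le e^{2\ell}$. By \eqref{hyp} and Lemma \ref{ptp},
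\begin{equation}\label{crude}
M=e^{o(\ell)},\qquad\cK(n)\le e^{o(\ell)}/n\quad\text{for }1\le n\le e^{S'} .
\end{equation}
We write $\tO(x)$ for a quantity bounded by $Cx$ times a fixed power of $\ell$. All the powers produced below are smaller than $\ell^{100}=S^{1/50}$.

\subsection{Factorization}
The next lemma uses only the first two conditions of \eqref{hyp}.

\begin{lemma}\label{fact}
Let $S/3\le r\le r'\le S'$, $n=\lfloor e^r\rfloor$ and $n'=\lfloor e^{r'}\rfloor$. Up to negligible errors,
$$\cL(r')-\cL(r+\ell)\le\log\E[V_{n,n'}^q]\le\cL(r')-\cL(r-\ell).$$
\end{lemma}

\begin{proof}
For the first inequality we may assume that $n_0:=\lfloor e^{r+\ell}\rfloor<n'$. Erase the disorder of $W_{n'}$ at times in $(n_0,n_0+n]$. By \eqref{erase} and \eqref{crude}, the $q$-th moment changes by at most $e^{o(\ell)}n/n_0$. By Jensen's inequality, it is then at most $M_{n_0}\E V_{n,n'}^q$.

For the second, let $n_0:=\lfloor e^{r-\ell}\rfloor$ and erase the disorder at times in $(n_0,n]$. If $(n_0,x)$ is even, then
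$$|P_{n-n_0}(\cdot-x)-P_n|_1\le Ce^{-\ell/2}(1+|x|/\sqrt{n_0}).$$
By Minkowski's inequality and \eqref{holder}, the resulting partition function is within $CM^Ce^{-\ell/2}$ of $W_{n_0}V_{n,n'}$ in $L^q$. The two factors are independent.
\end{proof}

\begin{lemma}\label{cell}
Consider a cell of scale $r\in[S/2,S']$ and let $\rho:=\E V_{j,k}^q-1$. If $f:\Lambda\to\R$ is deterministic and $|f|_1\le2a$, then
$$\E[\phi(a,\langle\sigma,f\rangle)]\le C(\ell^3\rho+e^{-c\ell})\,k\,|f|_q^q .$$
\end{lemma}

\begin{proof}
Splitting $f$ by sign, we may assume $f\ge0$ and $a=|f|_1$. Reverse time and restore the disorder on all of $(j,k]\times\Z^d$. This can only increase $\E B(a,\langle\sigma,f\rangle)$. Let $T_i(y,x)$ be the partition function from $(0,y)$ to $(i,x)$ with disorder at times in $(j,i)$, and let $T_i(y):=\sum_xT_i(y,x)$. By \eqref{onestep}, the quantity to be bounded is at most
$$C\sum_{j<i\le k}\sum_x\E F\Big(\sum_yf(y)T_i(y,x),\sum_yf(y)T_i(y)\Big).$$
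The function $F^{1/q}$ is convex and homogeneous of degree one. By the inequalities of Minkowski and Young, the sum is at most $|f|_q^q\sum_i|\varphi_i|_1^q$, where $\varphi_i(x)^q:=\E F(T_i(0,x),T_i(0))$.

By \eqref{onestep}, $\sum_i|\varphi_i|_q^q\le C\rho$. By H\"older's inequality, the points $|x|\le\ell\sqrt k$ thus contribute at most $C(\ell^2k)^{1+\theta}\rho\le C\ell^3k\rho$ to $\sum_i|\varphi_i|_1^q$. For the other points we use $\varphi_i(x)\le\|\hat W_i(x)\|_q$, H\"older's inequality with weight $e^{|x|/\sqrt k}$, and \eqref{expo}. They contribute at most $Cke^{-\ell/2}J_k$, and $J_k=e^{o(\ell)}$.
\end{proof}

\subsection{Decomposition into cells}
Fix $r\in[S/2,S']$. Let $Z$ be the partition function with initial law $\nu$ and disorder on $R$, in one of the following two cases. Primes refer to a second scale $r'$.
\begin{itemize}
\item[(I)] $\nu=\delta_0$ and $R=(n,n']\times\Z^d$, where $K^3k\le n\le n'/2$ and $n'\le e^{S'}$. Here $Z=V_{n,n'}$.
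\item[(II)] $\nu$ is uniform on $\Lambda'$ and $R=Q'$, where $r+\sqrt S\le r'\le S'$. By time reversal, $Z$ has the law of $1+\Xi'$.
\end{itemize}
Let $h(i,x):=(P_i*\nu)(x)$ and $\cH:=\sum_{z\in R}h(z)^q$. Then $\cH\asymp\log(n'/n)$ in case (I), and $\cH\asymp k'v'^{1-q}$ in case (II).

Let $\alpha$ index the translates of the cell by $k\Z\times L\Z^d$ which lie in $R$. Define $Q_\alpha,\Lambda_\alpha,\sigma_\alpha,\Xi_\alpha$ accordingly, and let $h_\alpha$ be the minimum of $h$ on cell $\alpha$. We have
\begin{equation}\label{flat}
\sum_\alpha\sum_{z\in Q_\alpha}(h(z)-h_\alpha)^q+\Big|\cH-\sum_\alpha kvh_\alpha^q\Big|\le Ce^{-c\ell}\cH .
\end{equation}
In case (I), this follows from Gaussian tails and the bound $Ci^{-d/2}K^{-1/2}$ on the oscillation of $h$ in a cell at time $i$. In case (II), $h\le1/v'$, and $1-v'h$ is negligible outside a boundary layer of negligible relative volume.

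Let $R_0:=\bigcup_\alpha Q_\alpha$. For $y\in\Lambda_\alpha$, let $U_\alpha(y)$ be the partition function started from $y$ at the final time of cell $\alpha$, with disorder on $R_0$. Let $\bar U_\alpha$ be its average over $\Lambda_\alpha$.

\begin{lemma}\label{decomp}
There are random variables $Z_\alpha\ge h_\alpha v\bar U_\alpha$ such that
$$\E Z^q-1=\sum_\alpha\E\big[B(Z_\alpha,h_\alpha\langle\sigma_\alpha,U_\alpha\rangle)\big]+O(e^{-c\ell}\cH).$$
The pair $(Z_\alpha,U_\alpha)$ is independent of $\sigma_\alpha$, and $\|Z_\alpha-1\|_q\le\|Z-1\|_q+O(e^{-c\ell})$.
\end{lemma}

\begin{proof}
By \eqref{erase}, erasing the disorder on $R\setminus R_0$ costs $O(e^{-c\ell}\cH)$. Indeed, in case (I) the erased times have density $O(1/K)$, and time $i$ costs at most $CM\cK(i)$. In case (II) a negligible fraction of the sites is erased, and each costs at most $CM^2v'^{-q}$.

Let $Z^{(i)}$ be the partition function with disorder on the part of $R_0$ after time $ik$. Put $\delta_\alpha:=h_\alpha\langle\sigma_\alpha,U_\alpha\rangle$, and let $\sum^{(i)}$ denote a sum over the cells in the time slab $[ik,(i+1)k]$. Expand the product of the weights $1+\xi_z$ according to the earliest factor $\xi_z$. This gives
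$$Z^{(i)}-Z^{(i+1)}=\sum\nolimits^{(i)}\sum_{z\in Q_\alpha}\xi_zh(z)W(z),\qquad\delta_\alpha=\sum_{z\in Q_\alpha}\xi_zh_\alpha W'(z).$$
Here $W(z)$ is the partition function from $z$ with disorder on $R_0$. In $W'(z)$, the other cores of the slab are erased and the path must end the slab in $\Lambda_\alpha$. Both depend only on times after that of $z$, and both have $q$-th moment at most $M$. They differ only through paths that exit the cell by its sides. By \eqref{holder}, $\|W(z)-W'(z)\|_q$ is negligible if $z$ is at distance at least $\sqrt{Kk}$ from these sides. This excludes a negligible fraction of the sites. The martingale inequality and \eqref{flat} give
$$\sum_i\E\Big|Z^{(i)}-Z^{(i+1)}-\sum\nolimits^{(i)}\delta_\alpha\Big|^q\le Ce^{-c\ell}\cH,\qquad\sum_i\E|Z^{(i)}-Z^{(i+1)}|^q\le CM\cH .$$
Telescoping in $i$ and using \eqref{stab}, we get
$$\E Z^q-1=\sum_i\E B\Big(Z^{(i+1)},\sum\nolimits^{(i)}\delta_\alpha\Big)+O(e^{-c\ell}\cH).$$

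Order the cells of each slab and set $Z_\alpha:=Z^{(i+1)}+\sum^{(i)}_{\alpha'<\alpha}\delta_{\alpha'}$. Given the later slabs, the $\delta_\alpha$ are independent and centered, so a second telescoping gives the formula. The lower bound on $Z_\alpha$ follows from $Z^{(i+1)}\ge\sum^{(i)}h_\alpha v\bar U_\alpha$ and $\delta_\alpha\ge-h_\alpha v\bar U_\alpha$. Finally, $Z^{(i+1)}$ is a conditional expectation of $Z$, and $\E|Z_\alpha-Z^{(i+1)}|^q\le CM\sum^{(i)}kvh_{\alpha'}^q$ is negligible.
\end{proof}

\begin{lemma}\label{apriori}
Let $T:=S^{1-\eps}$. For $S-T/4\le r\le r'\le S'$ we have $\cL(r')-\cL(r)=\tO((r'-r+1)/S)$.
\end{lemma}

\begin{proof}
By \eqref{hyp} and the pigeonhole principle, some $r_0\in[S-3T/4,S-T/2]$ satisfies $\cL(r_0)-\cL(r_0-4\ell)\le C\ell/T$. For cells of scale $r_0$, Lemma \ref{fact} gives $\rho=\tO(1/S)$ and $\E U_\alpha(y)^q\le C$. Apply Lemma \ref{decomp} with these cells in case (I), with $n=\lfloor e^{r'-1-\ell}\rfloor$ and $n'=\lfloor e^{r'}\rfloor$. By Lemma \ref{cell}, used conditionally on $U_\alpha$,
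$$\E V_{n,n'}^q-1\le C\sum_\alpha h_\alpha^q\,\E\phi(v\bar U_\alpha,\langle\sigma_\alpha,U_\alpha\rangle)+O(e^{-c\ell})=\tO(1/S).$$
Lemma \ref{fact} gives $\cL(r')-\cL(r'-1)=\tO(1/S)$, and we sum these bounds.
\end{proof}

\subsection{One step of the recursion}
Let $r=r_i$, $r'=r_{i+1}$ and $t:=r'-r$. For the cell of scale $r$ and $a\ge v$, set
$$G_\theta(a):=(kv)^{-1}\E[B_q(a,v\Xi)],\qquad\sa_i:=c_*\big(G_0(v)-G_0(v')\big)\ge0 .$$
Thus $m(r)=c_*v^{p-q}G_\theta(v)$. The measure in Proposition \ref{rg} is $\sA:=\sum_i\sa_i\delta_{r_{i+1}}$.

\begin{lemma}\label{step}
If $S-T/8\le r<r'\le S'$, then $m(r)$ and $m(r')$ are $\tO(1/S)$, and
\begin{align}
\cL(r')-\cL(r)&=t\,m(r)+\tO(t\sa_i+S^{-1/4}),\label{S1}\\
m(r')&=e^{-\theta t+\cL(r')-\cL(r)}m(r)-\sa_i+\tO(S^{-1/12}\sa_i+S^{-5/4}).\label{S2}
\end{align}
\end{lemma}

\begin{proof}
Here $t\asymp S^{5/6}$. Write $G=G_\theta$. By \eqref{dq} and homogeneity,
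\begin{equation}\label{transport}
c_*v^{p-q}\big(G(v)-G(v')\big)=\sa_i(1+O(t/S)).
\end{equation}
Lemmas \ref{fact} and \ref{apriori} give
\begin{equation}\label{windows}
\rho=\tO(1/S),\qquad\E V_{j,k'}^q-\E V_{K^3k,k'}^q=\tO(1/S),\qquad\E V_{j,k'}^q-1=\tO(t/S).
\end{equation}
Lemma \ref{cell} with $f=1$ gives $G(v)=\tO(1/S)$. So $m(r)=\tO(1/S)$, and likewise for $r'$. We apply Lemma \ref{decomp} in case (II), and in case (I) with $(n,n')=(K^3k,k')$.

\emph{Replacing $U_\alpha$ by its average.} Let $U'_\alpha$ be $U_\alpha$ with the disorder erased during its first $K^3k$ steps. Then $U_\alpha(y)-U_\alpha'(y)$ is a conditional expectation of a translate of $V_{j,k'}-V_{K^3k,k'}$. Also, $\|U'_\alpha(y)-U'_\alpha(y')\|_q\le CML/\sqrt{K^3k}$ is negligible. Hence \eqref{erase} and \eqref{windows} give
\begin{equation}\label{close}
\begin{gathered}
\|U_\alpha(y)-\bar U_\alpha\|_q+\|U'_\alpha(y)-\bar U_\alpha\|_q=\tO(S^{-1/2}),\\
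\|\bar U_\alpha-1\|_q+\|Z_\alpha-1\|_q\le2\|V_{j,k'}-1\|_q+O(e^{-c\ell})=\tO(S^{-1/12}).
\end{gathered}
\end{equation}
By Lemma \ref{cell},
$$\E\phi(v\bar U_\alpha,v\bar U_\alpha\Xi_\alpha)=\tO(kv/S),\qquad\E\phi(v\bar U_\alpha,\langle\sigma_\alpha,U_\alpha-\bar U_\alpha\rangle)=\tO(kvS^{-3/2}).$$
Using \eqref{stab} with $\eta=S^{-1/4}$, and $Z_\alpha\ge h_\alpha v\bar U_\alpha$, we obtain
\begin{equation}\label{star}
\E Z^q-1=\sum_{\alpha:\,h_\alpha>0}kvh_\alpha^qE_\alpha+\tO(S^{-5/4}\cH),\qquad E_\alpha:=\E\Big[\bar U_\alpha^q\,G\Big(\frac{Z_\alpha}{h_\alpha\bar U_\alpha}\Big)\Big].
\end{equation}
We always have $E_\alpha\le CG(v)$. As $G$ is convex and nonincreasing,
$$|G(a)-G(a')|\le2\,|a/a'-1|\,(G(v)-G(a'))\qquad\text{for }a\ge v,\ a'\ge2v.$$
By \eqref{transport}, \eqref{close} and H\"older's inequality, it follows that
\begin{equation}\label{Ealpha}
E_\alpha=\E[\bar U_\alpha^q]\,G(1/h_\alpha)+\tO(S^{-1/12}\sa_i)\qquad\text{if }2v\le1/h_\alpha\le2v' .
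\end{equation}

\emph{Case (I).} All cells have $1/h_\alpha\ge2v$. Those with $1/h_\alpha>v'$ contribute at most $k'v'^{1-q}$ to $\sum kvh_\alpha^q$, which is negligible. For the others, $E_\alpha=G(v)+\tO(\sa_i+S^{-13/12})$. The local limit theorem gives $|P_n|_q^q=c_*n^{-1-\theta}(1+O(1/S))$ for $\log n\asymp S$. Therefore $\cH=c_*v^{p-q}\,t\,(1+O(t/S))$, and
$$\E Z^q-1=t\,m(r)+\tO(t\sa_i+S^{-1/4}).$$
By Lemmas \ref{fact} and \ref{apriori}, the left side is $\cL(r')-\cL(r)+\tO(t^2/S^2)$. This proves \eqref{S1}.

\emph{Case (II).} All but a negligible fraction of the cells are at distance at least $2k'/K$ from the final time of $Q'$, and at least $L'/\sqrt K$ from its sides. For these, $1-v'h_\alpha$ is negligible, and we claim that
$$\E U'_\alpha(y)^q=e^{\cL(r')-\cL(r)}+\tO(1/S).$$
This moment is at most $\E V^q_{K^3k,k'}$. For a lower bound, truncate $U'_\alpha(y)$ after $k'/K$ steps. By \eqref{holder}, extending $R_0$ periodically in space has a negligible effect. By \eqref{erase} and \eqref{crude}, so does restoring the disorder between the cores after step $K^3k$. This leaves a translate of $V_{K^3k,\lfloor k'/K\rfloor}$, and the claim follows from Lemmas \ref{fact} and \ref{apriori}.

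By \eqref{close}, $\E\bar U_\alpha^q=e^{\cL(r')-\cL(r)}+\tO(S^{-1/2})$ for these cells. Multiplying \eqref{star} by $c_*v'^{p-1}/k'$ and using \eqref{Ealpha}, we find
$$m(r')=e^{\cL(r')-\cL(r)}c_*v'^{p-q}G(v')+\tO(S^{-1/12}\sa_i+S^{-5/4}).$$
Since $(v'/v)^{p-q}=e^{-\theta t}(1+\tO(1/S))$, equation \eqref{transport} gives \eqref{S2}.
\end{proof}

\subsection{Proof of Proposition \ref{rg}}
Move $S$ and $S'$ down to the nearest points $r_i$. There are $O(S^{1/6})$ steps between them. By \eqref{S2}, $\sa_i/2\le m(r_i)-m(r_{i+1})+\tO(S^{-7/6})$, so that $\sum_i\sa_i=\tO(1/S)$. Lemma \ref{step} also gives
\begin{align*}
Y(r')&=Y(r)-tD(r)+Y(S)\,\tO(t\sa_i+S^{-1/4}),\\
D(r')&=e^{-\theta t}D(r)-\sa_iY(r')+Y(S)\,\tO(S^{-1/12}\sa_i+S^{-5/4}).
\end{align*}
In $\Omega(r')$, the terms $tD_1D_2$ cancel, and so do the terms $\sa_iY_1Y_2$. Thus
$$\Omega(r')-\Omega(r)=t(\theta_1Y_2D_1-\theta_2Y_1D_2)(r)+Y_1(S)Y_2(S)\,\tO(S^{-1/12}\sa_i+S^{-5/4}).$$
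Sum \eqref{S1} and these three identities, after multiplying the one for $D$ by $e^{\theta r'}$. We obtain discrete versions of \eqref{R1}--\eqref{R3}, with $\tO(S^{-1/12})$ in place of $O(S^{-\gamma})$. Within one step, $m$ is constant, while $Y$ and $e^{\theta r}$ vary by a factor $1+\tO(S^{-1/6})$ by Lemma \ref{apriori}. We can therefore replace the sums by integrals and restore the end points. Since $1/12-1/50>\gamma$, this concludes the proof. \qed

\section{The order of the critical moment}\label{seccrit}

In this section $\beta=\beta_c$ and $y(s):=Y(s,0)$. By Theorem \ref{tail}, $y(s)\to0$, and $M_\infty(\theta):=\lim_nM_n(\theta)\asymp1/|\theta|$ for $\theta<0$. Together with Lemma \ref{lip}, this gives
\begin{equation}\label{Yneg}
Y(s,\theta)\asymp y(s)+|\theta|\qquad\text{for }\theta\le0 .
\end{equation}

\begin{proposition}\label{crit}
For $s\ge1$ we have $y(s)\asymp1/s$.
\end{proposition}

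\subsection{A rough bound}
We first prove that
\begin{equation}\label{rough}
y(s)\ge\exp(-s^{\eps/2})\quad\text{for some arbitrarily large }s .
\end{equation}
Suppose not. For large $s$, let $\theta:=-\exp(-s^{\eps/2})$, $N:=\lfloor e^s\rfloor$, $n:=N^2$ and $n_1:=\lfloor\exp((2\log s)^{2/\eps})\rfloor$. By \eqref{Yneg}, $M_N\asymp M_\infty\asymp1/|\theta|$ and $M_{n_1}\ge cs^2$. Lemma \ref{fact} gives $\E V_{n,4n}^q\le C$.

Let $i\in(n,2n]$, and let $W(x)$ and $W^\circ(x)$ be the partition functions from $(i,x)$ of lengths $4n-i$ and $n_1$. Apply \eqref{onestep} to time $i$. Then apply \eqref{holF} conditionally on the environment up to time $i+n_1$. The conditional $L^q$ norm of $W(x)$ lies between $(3n_1)^{-d}W^\circ(x)M_N^{1/q}$ and $W^\circ(x)M_\infty^{1/q}$. Hence
\begin{align*}
\E V_{i-1,4n}^q-\E V_{i,4n}^q&\ge c\sum_x\E F\big(P_i(x)W(x),\langle P_i,W\rangle\big)\\
&\ge cn_1^{-2d}M_N\sum_x\E F\big(P_i(x)W^\circ(x),\langle P_i,W^\circ\rangle\big).
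\end{align*}
Let $(i,x)$ be even with $|x|\le\sqrt n$, and let $\mathcal E:=\{W^\circ(x)\ge n^{d/2}\}$. By Theorem \ref{tail}, $\bbP(\mathcal E)^{1/q}\le Cn^{-d/2}$ and $\E[W^\circ(x)^q\ind_{\mathcal E}]\ge M_{n_1}-Cs\ge M_{n_1}/2$. Since $W^\circ(x')$ is independent of $\mathcal E$ when $|x'-x|>2n_1$,
$$\|\langle P_i,W^\circ\rangle\ind_{\mathcal E}\|_q\le Cn_1^dn^{-d/2}M_{n_1}^{1/q}.$$
By \eqref{holF} on $\mathcal E$, the term $x$ of the last sum is at least $cn_1^{-d}n^{-1-d/2}$. Summing over $x$ and $i$ gives $\E V_{n,4n}^q\ge cn_1^{-3d}/|\theta|$. This tends to infinity with $s$, a contradiction.

\subsection{The upper bound}
Fix a large $h$. Call $s$ \emph{high} if $sy(s)\ge h^2$ and $y(s/2)\le4y(s)$. If $sy(s)$ is unbounded, there are arbitrarily large high $s$: take points at which $sy(s)$ exceeds half its running supremum.

Let $s$ be large and high, and let $\theta=h/s$. Let $s'$ be the minimum of $2s$ and the first time at which $y\le y(s)/2$. Lemma \ref{lip} gives $|Y(\cdot,\theta)-y|\le Cy(s)/h$. So Proposition \ref{rg} applies to $\theta$ and to $0$, on $[0.6s,s]$ and on $[s,s']$. By \eqref{R4} with $s_0=0.7s$, followed by \eqref{R2},
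$$D(r,\theta)\le\big(Ce^{-0.3h}+O(s^{-\gamma})\big)\,y(s)/s\qquad\text{for }r\in[s,s'],$$
where $C$ does not depend on $h$. By \eqref{R1}, $y(s')>y(s)/2$. Thus $s'=2s$, and $2s$ is high.

Since $B\asymp\phi$, we have $m(r,\theta')\le Cm(r,\theta)$ for $\theta'\le\theta$. Setting $e(s):=s\,m(s,h/s)$, we deduce from \eqref{R1} and \eqref{R2} that
$$e(2s)\le Ce^{-h}e(s)+O(s^{-\gamma}),\qquad\log\frac{y(s)}{y(2s)}\le Ce(s)+O(s^{-\gamma}).$$
Iterating along the high points $2^is$ shows that $y$ has a positive limit, which is false. Hence $y(s)\le C/s$.

\subsection{The lower bound}
Fix a large $A$. Call $s$ \emph{regular} if $y(s)\ge\exp(-2s^{\eps/2})$ and $y(s-s^{1-\eps})\le A^2y(s)$. By \eqref{rough} and the pigeonhole principle on $[s/2,s]$, there are arbitrarily large regular points. Let $s_1$ be one of them and put $y_1:=y(s_1)$. Let $s_2=s_1+T$ be the first time at which $y\le y_1/A$. We claim that $T\ge c/y_1$, with $c$ depending on $A$.

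We may assume $T\le1/y_1$. Take $\theta_1=-y_1$ and $\theta_2=-y_1/A$. By \eqref{Yneg}, $Y_1/Y_2\asymp1$ at $s_1$ and $Y_1/Y_2\asymp A$ at $s_2$, uniformly in $A$. We fix $A$ so that $\log(Y_1/Y_2)$ increases by at least $2$ between these points, and from now on constants depend on $A$. We have $Y_1\asymp Y_2\asymp y_1$ on $[s_1-s_1^{1-\eps},\infty)$, and $s_1\le C/y_1$ by the upper bound. For any fixed $A'$, Proposition \ref{rg} therefore applies throughout $[s_1,s_2+A'T]$ when $s_1$ is large.

By \eqref{R1}, $\int_{s_1}^{s_2}\Omega/(Y_1Y_2)\ge1$. So some $s\in[s_1,s_2]$ satisfies $\Omega(s)\ge cy_1^2(T^{-1}+s^{-1-\gamma/2})$. Also by \eqref{R1}, the integrals of $D_1$ and $D_2$ over the whole interval are at most $Cy_1$. Since $\theta_2<0$, \eqref{R3} yields $\Omega\ge cy_1^2/T-Cy_1^3$ on $[s_2,s_2+A'T]$. Integrating and using $\Omega\le Y_1D_2$, we get
$$A'(c-Cy_1T)\le C,$$
with constants independent of $A'$. Taking $A'$ large proves the claim.

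The claim gives $y(s_2)\ge c/s_2$ and $T\ge cs_1$, so $s_2$ is regular. Iterating, we obtain a sequence $s_i\to\infty$ with $s_{i+1}\ge c/y(s_i)$. For $s\in[s_{i+1},s_{i+2}]$ we conclude that $y(s)\ge cy(s_i)\ge c'/s$. \qed

\section{The scaling limit}\label{seclim}

\subsection{The near-critical window}
Let $M(s,\beta):=\E[(W^\beta_{\lfloor e^s\rfloor})^p]$ and
$$S(\beta):=\inf\big\{s\ge1:\ M(s,\beta)/M(s,\beta_c)\notin(\tfrac12,2)\big\}\in[1,\infty].$$
By continuity, $S(\beta)\to\infty$ as $\beta\to\beta_c$. By Proposition \ref{crit}, $Y(s,0)\asymp1/s$ for $1\le s\le S(\beta)$.

\begin{lemma}\label{analytic}
For $C\le s\le S(\beta)$, the functions $Y(s,\cdot)$ and $m(s,\cdot)$ extend analytically to the complex disc $|\theta|\le c/s$, where they are bounded by $C/s$.
\end{lemma}

\begin{proof}
By Lemma \ref{lip}, $Y(r,\theta)\asymp1/s$ for $r\in[s/4,s]$ and real $|\theta|\le c/s$. Then \eqref{R4} gives $m(s,\theta)\le C/s$. For complex $\theta$, use $|W^q|=W^{\Re q}$ and $|B_q|\le CB_{\Re q}$, which follows from \eqref{defB}. By Cauchy's estimate, $|1/Y|\ge cs$ on a smaller disc.
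\end{proof}

\subsection{Identification of the limit}
For $\tau\in\R$ let $\chi_\tau(s):=2\sqrt\tau\cot(\sqrt\tau s)$, with $\chi_0(s)=2/s$. This is the solution of $\chi'=-\chi^2/2-2\tau$ with $\chi(0+)=\infty$. When $\tau>0$ and $s\ge\pi/\sqrt\tau$, we set $\chi_\tau(s):=-\infty$.

\begin{proposition}\label{limit}
Let $S_n\to\infty$, and let $\beta_n$ satisfy $S_n\le S(\beta_n)$. Along a subsequence, there are $\kappa>0$ and $\tau<\pi^2$ such that, at inverse temperature $\beta_n$,
$$S_nY(S_ns,\theta/S_n)\to\kappa(\chi_\tau(s)-\theta)_+$$
locally uniformly on $(0,\infty)\times\R$, and
$$S_nm(S_ns,\theta/S_n)\to\frac{-\chi_\tau'(s)}{\chi_\tau(s)-\theta}\qquad\text{whenever }\theta<\chi_\tau(s).$$
\end{proposition}

\begin{proof}
\emph{Compactness.} Set $Y_n(s,\theta):=S_nY(S_ns,\theta/S_n)$, $D_n(s,\theta):=S_n^2D(S_ns,\theta/S_n)$ and $\sA_n:=S_n\sA(S_n\,\cdot)$. The $Y_n$ are nonincreasing in both variables and uniformly Lipschitz in $\theta$, and $Y_n(s,0)\asymp1/s$ on $[1/S_n,1]$. By Helly's theorem, a subsequence converges pointwise to some $Y_\infty$.

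Fix $\theta$ and $\eta>0$. On compact subsets of $(0,\infty)$, Proposition \ref{rg} applies up to and including the first time at which $Y_n\le\eta$. There, \eqref{R4} bounds $\limsup D_n$ locally by a constant independent of $\eta$. By \eqref{R1}, $\max(Y_\infty,\eta)$ is locally Lipschitz in $s$, uniformly in $\eta$. Thus $Y_\infty$ is continuous and the convergence is locally uniform.

The set $\{s:Y_\infty(s,\theta)>0\}$ is a nonempty interval $(0,s_\theta)$. Let $s^*:=\sup_\theta s_\theta>1$. By \eqref{R2}, the measures $\sA_n$ are locally bounded on $(0,s^*)$. We may assume that they converge vaguely there to some $\sA_\infty$. By \eqref{R2} with $\theta=0$, $\sA_\infty([s,2s])\le C/s$ for small $s$. By \eqref{R1} and \eqref{R2},
\begin{equation}\label{ode}
\partial_s^2Y_\infty+\theta\,\partial_sY_\infty=Y_\infty\sA_\infty\qquad\text{on }(0,s_\theta)
\end{equation}
in the sense of distributions. As $e^{\theta s}D_n$ is nonincreasing up to $o(1)$, we also have $D_n\to-\partial_sY_\infty$ there, away from the atoms of $\sA_\infty$.

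\emph{The limit is affine in $\theta$.} Let $s_0$ be small and not an atom. By Lemma \ref{analytic} and Vitali's theorem, $Y_\infty(s_0,\cdot)$ and $\partial_sY_\infty(s_0,\cdot)$ are analytic on $|\theta|<c/s_0$, with bounds $C/s_0$ and $C/s_0^2$. Let $\hat Y(\cdot,\theta)$ be the solution of \eqref{ode} on $(0,s^*)$ with these data at $s_0$. For $s>s_0$,
$$\hat Y(s)=\hat Y(s_0)+\frac{1-e^{-\theta(s-s_0)}}\theta\,\partial_s\hat Y(s_0)+\int_{(s_0,s)}\frac{1-e^{-\theta(s-r)}}\theta\,\hat Y(r)\sA_\infty(\dd r).$$
Different choices of $s_0$ agree for small real $\theta$, and hence on their common disc. Letting $s_0\downarrow0$, we obtain for each $s<s^*$ an entire function $\hat Y(s,\cdot)$. It equals $Y_\infty(s,\theta)$ when $\theta$ is real and $s<s_\theta$.

For large $|\theta|$, choose $s_0\asymp1/|\theta|$, so that $\sA_\infty((s_0,s))\le C_s|\theta|$. Gronwall's lemma gives
$$|\hat Y(s,\theta)|\le C_s|\theta|\exp\big(s\max(0,-\Re\theta)\big).$$
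For large negative real $\theta$ we have $s<s_\theta$, so $0<\hat Y(s,\theta)\le C_s|\theta|$ by Lemma \ref{lip}. The entire function $(\hat Y(s,\theta)-\hat Y(s,0))/\theta$ is thus of exponential type, and it is bounded on the closed right half-plane and on the negative real axis. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants, it is bounded, and hence constant. So $\hat Y(s,\theta)=\alpha(s)-\kappa(s)\theta$.

\emph{Solving the equation.} Comparing the coefficients of $\theta^2$, $\theta$ and $1$ in \eqref{ode} gives
$$\kappa'=0,\qquad\alpha'=-\kappa\sA_\infty,\qquad\alpha''=\alpha\sA_\infty .$$
Since $\alpha(s)\asymp1/s$ near $0$, we have $\kappa>0$. The function $\chi:=\alpha/\kappa$ solves $\chi''=-\chi\chi'$ with $\chi(0+)=\infty$. So $\chi=\chi_\tau$ for some $\tau$, and $\sA_\infty$ has no atoms. By continuity and monotonicity, $Y_\infty=\hat Y_+$ on $(0,s^*)$. If $s^*<\infty$, then $Y_\infty(s^*,\cdot)=0$, which forces $\chi_\tau(s^*-)=-\infty$. Finally $\tau<\pi^2$, because $s^*>1$.
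\end{proof}

\subsection{Two almost conserved quantities}
Consider the odd function of $\theta$
$$\mathcal W(s,\theta):=Y(s,\theta)Y(s,-\theta)\big(m(s,\theta)-m(s,-\theta)-\theta\big)=w_1(s)\theta+w_3(s)\theta^3+\cdots .$$
Let $C\le s\le s'\le\min(2s,S(\beta))$. Use \eqref{R3} with $(\theta_1,\theta_2)=(-\theta,\theta)$, and use \eqref{R1} to evaluate the increment of $Y_1Y_2$. This gives $\mathcal W(s',\theta)-\mathcal W(s,\theta)=O(s^{-3-\gamma})$ for real $|\theta|\le c/s$. By Lemma \ref{analytic}, the difference is $O(s^{-3})$ on the complex disc of that radius. By the two-constants theorem, it is $O(s^{-3-\gamma'})$ on the disc of half the radius, for some fixed $\gamma'\in(0,\gamma)$. Cauchy's formula and a dyadic summation give, for $C\le s\le s'\le S(\beta)$,
\begin{equation}\label{conserved}
w_1(s')-w_1(s)=O(s^{-2-\gamma'}),\qquad w_3(s')-w_3(s)=O(s^{-\gamma'}).
\end{equation}
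In Proposition \ref{limit}, $S_n^3\mathcal W(S_n,\theta/S_n)\to\kappa^2(4\tau\theta+\theta^3)$ for small real $\theta$. By Vitali's theorem,
\begin{equation}\label{wlimit}
S_n^2w_1(S_n)\to4\kappa^2\tau,\qquad w_3(S_n)\to\kappa^2 .
\end{equation}
For fixed $s$, $w_3(s)$ is continuous in $\beta$. By \eqref{conserved}, \emph{all limits with $\beta_n\to\beta_c$ have the same $\kappa$}, given by $\kappa^2=\lim_{s\to\infty}w_3(s)|_{\beta=\beta_c}$.

\section{Proof of Theorem \ref{moments}}\label{secbeta}

When $\beta_n=\beta_c$, Proposition \ref{crit} forces $\tau=0$ in Proposition \ref{limit}. Hence $sy(s)\to2\kappa$, which is (i). For (ii), we must find the asymptotics of $S(\beta)$.

\subsection{Convexity in the temperature}
The functions $\Phi$ below are those of Lata{\l}a and Oleszkiewicz \cite{LO}.

\begin{lemma}\label{convex}
There is $C_0>0$ with the following property. Let $Z$ be a polynomial in the weights, with nonnegative coefficients and affine in each weight. Let $\Phi$ be continuous on $[0,\infty)$ and smooth on $(0,\infty)$, with $1/\Phi''$ positive and concave. Then, on $[\beta_0,2\beta_c]$, $\E\Phi(Z)$ is a nondecreasing convex function of
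$$u:=(1-e^{-C_0(\beta-\beta_c)})/C_0 .$$
\end{lemma}

\begin{proof}
Give each site its own parameter $\beta_z$. Write $Z=a+b\zeta_z$ and $\psi(t):=\Phi(a+bt)$. Averaging over $\zeta_z$ alone,
$$\partial_\beta\E\psi(\zeta)=\int_0^\infty\psi''(t)k_\beta(t)\dd t,\qquad k_\beta(t):=\E\big[(\omega-\lambda'(\beta))\zeta\ind_{\{\zeta>t\}}\big]\ge0 .$$
This formula also shows that $\zeta$ increases with $\beta$ in the convex order, as in \cite{CY06}.

By concavity of $1/\Phi''$, $\psi''(t)$ lies between $\psi''(1)$ and $\psi''(1)/t$. Hence $\partial_\beta\E\psi(\zeta)\ge c\psi''(1)$. Subtracting from $\psi$ its tangent at $1$ and differentiating twice under the expectation, we also get $|\partial_\beta^2\E\psi(\zeta)|\le C\psi''(1)$. Thus $\partial_{\beta_z}^2\E\Phi(Z)\ge-C_0\,\partial_{\beta_z}\E\Phi(Z)$.

The function $(b,x)\mapsto b^2\Phi''(x)$ is jointly convex, since $b^2/w$ is convex in $(b,w)$ and nonincreasing in $w$. So $\psi''(t)$ is convex in each of the other weights, and the mixed second derivatives of $\E\Phi(Z)$ are nonnegative. Summing over sites gives $\partial_\beta^2\E\Phi(Z)\ge-C_0\,\partial_\beta\E\Phi(Z)$, which is convexity in $u$.
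\end{proof}

In the rest of this section we use this $u$ as the parameter. This is harmless, since $u\sim\beta-\beta_c$. The lemma applies to $M(s,u)$. It also applies to $\Phi(x)=(x+a_0-1)^p\log(x+a_0-1)$ for a large fixed $a_0$, because $x^{2-p}/(\log x+C)$ is concave for large $x$. Taking $Z=1+\Xi$, for the cell which defines $m(s)$, we find that
$$\Psi(s,u):=\frac{4c_*}d\,\frac{v^{p-1}}k\,\E\big[\partial_qB_q(a_0,\Xi)\big]_{q=p}-1$$
is convex in $u$. By \eqref{dq}, replacing $a_0$ by $1$ changes $\Psi$ by $O(m(s,0))$. Since $w_1=Y(s,0)^2(2\partial_\theta m(s,0)-1)$, we obtain
\begin{equation}\label{w1}
w_1(s,u)=\Psi(s,u)/M(s,u)^2+O(s^{-3})\qquad\text{for }C\le s\le S(u).
\end{equation}

\subsection{The exponent of the window}
If $S(u)=\infty$, then $w_1(s,u)\to0$ as $s\to\infty$. By \eqref{conserved} and \eqref{w1}, this gives $\Psi(s,u)=O(s^{-\gamma'})$. In particular this holds for $u=0$. At $\beta_0$, the $L^2$ bound and the expansion of $\Xi$ by its earliest factor $\xi_z$ give $\E\Xi^2\le Ck/v$. Hence $0\le\Psi+1\le Cv^{p-2}\to0$ there. By convexity, $\limsup_s\Psi(s,u)<0$ for every $u<0$, and so $S(u)<\infty$ for $u<0$.

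Convexity also gives $M(s,2u)\ge3M(s,0)-2M(s,-u)$. Taking $s=S(-u)$, we find
\begin{equation}\label{compare}
S(2u)\le S(-u)<\infty\qquad\text{for small }u>0 .
\end{equation}

Set $\Delta(u):=w_1(S(u),u)$ and $\Delta(0):=0$. Apply Proposition \ref{limit} with $S_n=S(u_n)$. By the definition of $S$ and part (i), $\chi_\tau(1)=1$ if $u_n\downarrow0$, and $\chi_\tau(1)=4$ if $u_n\uparrow0$. These equations determine values $\tau_+>0$ and $\tau_-<0$. By \eqref{wlimit}, \eqref{conserved} and \eqref{w1},
\begin{align}
\Delta(u)&\sim4\kappa^2\tau_\pm S(u)^{-2}&&\text{as }u\to0\pm,\label{DS}\\
\Delta(u)&=\Psi(s,u)/M(s,u)^2+O(s^{-2-\gamma'})&&\text{for }C\le s\le S(u).\label{DP}
\end{align}

Take $s=\eta S(u)$. By Proposition \ref{limit}, $M(s,u)/M(s,0)\to1$ when $u\to0$ and then $\eta\to0$. By monotonicity the same holds for $M(s,u/2)/M(s,0)$, and $S(u/2)\ge S(u)$. Since $\Psi(s,u/2)\le\frac12\Psi(s,u)+O(s^{-\gamma'})$, we deduce from \eqref{DS} and \eqref{DP} that, for both signs of $u$,
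$$\Delta(u/2)\le\tfrac12\Delta(u)+o(|\Delta(u)|).$$
Iterating, and using \eqref{DS} and the monotonicity of $S$ on each side of $0$, we get $S(u)\ge u^{-1/2+o(1)}$ and $S(-u)\le u^{-1/2+o(1)}$ as $u\downarrow0$. With \eqref{compare}, this gives for both signs
\begin{equation}\label{exponent}
S(u)=|u|^{-1/2+o(1)},\qquad|\Delta(u)|=|u|^{1+o(1)} .
\end{equation}

\subsection{The sharp asymptotics}
Let $\eta:=\gamma'/10$. For small $u>0$ take $s:=u^{-1/2+\eta}$. By \eqref{exponent}, $s<S(\pm u^{1-\eta})$. Convexity of $M(s,\cdot)$ then gives $M(s,u')=M(s,0)(1+O(u^\eta))$ for $|u'|\le u$. By \eqref{DP} and \eqref{exponent},
$$\Delta(u')=\Psi(s,u')/M(s,0)^2+O(u^{1+\eta/2})\qquad\text{for }|u'|\le u .$$
The main term is convex in $u'$. So the slope $\delta(u):=\Delta(u)/u>0$ satisfies, for $u'\in[u/2,u]$ and up to errors $O(u^{\eta/2})$,
$$\delta(-u)\le\delta(-u')\le\delta(u')\le\delta(u).$$
The errors are summable along dyadic sequences. Therefore $\delta(0+)$ exists and is finite, and $\delta(0+)\ge\delta(-u)-Cu^{\eta/2}$. By \eqref{exponent}, this lower bound is positive for small $u$. Now \eqref{DS} shows that $\sqrt u\,S(u)$ has a positive finite limit as $u\downarrow0$. Proposition \ref{limit} gives (ii), with
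$$\fc:=\frac\pi{\sqrt{\tau_+}}\lim_{u\downarrow0}\sqrt u\,S(u).$$
This completes the proof. \qed

\section{Proof of Theorem \ref{main}}\label{secfinal}

From now on $\beta=\beta_c+u$ with $u\downarrow0$.

\subsection{The upper bound on $|\f|$}

\begin{lemma}\label{upper}
For every $N\ge1$ we have $|\f(\beta)|\le CM_N^C/N$.
\end{lemma}

\begin{proof}
Let the walk start from an arbitrary law. By \eqref{onestep}, $W_n^{1/2}\exp(c\sum_{i\le n}I_i)$ is a supermartingale. By the Paley--Zygmund inequality, $\bbP(W_N\ge1/2)\ge2\eta$, where $\eta:=cM_N^{-1/(q-1)}$. Hence $\bbP(\sum_{i\le N}I_i\le b)\ge\eta$ for $b:=C\log(2/\eta)$, uniformly in the initial law. Since $I_i\le1$, the strong Markov property of the end-point distribution gives $\bbP(\sum_{i\le N}I_i>l(b+1))\le(1-\eta)^l$. By superadditivity and \eqref{onestep},
$$N|\f(\beta)|\le-\E\log W_N\le C\,\E\sum_{i\le N}I_i\le C(b+1)/\eta .\qedhere$$
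\end{proof}

For $t<\fc$, choose $\theta$ such that the limit in Theorem \ref{moments}(ii) is finite. Apply the lemma with that moment and $N=\lfloor e^{t/\sqrt u}\rfloor$. Letting $t\uparrow\fc$ gives $\limsup_{u\downarrow0}\sqrt u\log|\f(\beta_c+u)|\le-\fc$.

\subsection{Tests for the size-biased measure}
For the lower bound, we construct an event which is rare under $\bbP$ and typical after size-biasing. Let $\tilde\bbP_y$ be the joint law of the environment and of the walk started from $y$, tilted by $\prod_i\zeta_{i,X_i}$. Under $\tilde\bbP_y$, $X$ is still a simple random walk. Given everything up to time $n$, the time-shifted future has law $\tilde\bbP_{X_n}$.

Let $b:=1+d/2$. A \emph{test} of even size $n$ and height $x$ consists of a function $\sT$ of the environment up to time $n$, with values in $\Z\cup\{-\infty\}$, and of a \emph{profile} $g:\Z\to\R_+$ supported in $[x,2x]$. We require that for all $a\in\Z$ and all even $y$ with $|y|\le\sqrt n$,
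\begin{equation}\label{test}
\bbP(\sT\ge a)\le\sum_{a'\ge a}g(a')e^{-ba'},\qquad\tilde\bbP_y(\sT\ge a)\ge\sum_{a'\ge a}g(a')e^{-a'} .
\end{equation}
The \emph{strength} of the test is $x|g|_1$.

For large $x$, it suffices to prove \eqref{test} up to constant factors, for a profile supported in $[1.2x,1.8x]$. Indeed, since $b>1$, subtracting a constant from $\sT$ then gives a test whose profile is a translate of a constant multiple of $g$.

\begin{lemma}\label{first}
Fix $\eta,A>0$. For small $u$ there is a test of size at most $e^{\fc/\sqrt u}$ and height $x=\eta/\sqrt u$, whose strength is at least $A$ and stays bounded as $u\downarrow0$.
\end{lemma}

\begin{proof}
Let $t<\fc$ and $\chi:=\chi_{\pi^2/\fc^2}$. Consider the cell which defines $m(t/\sqrt u)$, and the measure
$$\frac{c_*v^{p-1}}{k\sqrt u}\,\E\Big[B_p(1,\Xi);\ \tfrac2d\sqrt u\log(1\vee\Xi)\in\dd z\Big].$$
As $q\to p$ we have $B_q(1,y)=(1+o(1))B_p(1,y)(1\vee y)^{q-p}$, uniformly in $y\ge-1$. By Proposition \ref{limit}, the integral of $e^{\theta z}$ against this measure tends to $-\chi'(t)/(\chi(t)-\theta)$ for every $\theta<\chi(t)$. By the continuity theorem for Laplace transforms, the measure converges vaguely to $-\chi'(t)e^{-\chi(t)z}\dd z$ on $\R_+$.

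Let $\mathsf h:=\lfloor\frac2d\log(1\vee\Xi)\rfloor$, and let $g(a):=k^{-1}v^{p-1}\E[\Xi^p;\mathsf h=a]$ for $a\in[1.2x,1.8x]$. Replace by zero the values of $g$ smaller than $x^{-3}$. Then
$$x|g|_1\to\frac{-\eta\chi'(t)}{c_*}\int_{1.2\eta}^{1.8\eta}e^{-\chi(t)z}\dd z,$$
which is as large as we wish if $t$ is close to $\fc$.

Take $n=2L^2$, which is at most $e^{\fc/\sqrt u}$ for small $u$. Consider the translates $\alpha$ of the cell by multiples of $k$ in time which lie between times $L^2$ and $2L^2$. There are about $L^2/k\asymp v^{p-1}/k$ of them. Let $\sT$ be the largest $\mathsf h_\alpha$ that belongs to the support of $g$, or $-\infty$ if there is none. Since $\Xi^p\asymp e^{b\mathsf h}$ when $\Xi\ge1$, a union bound gives the first inequality of \eqref{test} up to a constant.

For the second, let $\mathcal E_\alpha$ be the event that $\mathsf h_\alpha\ge a$, that $g(\mathsf h_\alpha)>0$, and that the walk is in $\Lambda$ at the end of cell $\alpha$. At the beginning of the cell, the law of the walk is at most $CL^{-d}$ everywhere, and at least $cL^{-d}$ at the even points within distance $L$ of $\Lambda$. Hence, up to an additive error $O(e^{-cK^2})$,
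$$\tilde\bbP_y(\mathcal E_\alpha)\asymp\E[1+\Xi;\ \mathsf h\ge a,\ g(\mathsf h)>0]\asymp\frac k{L^2}\sum_{a'\ge a}g(a')e^{-a'} .$$
The right side is either zero or at least $e^{-3x}$, so the error can be ignored in the lower bound. Each cell begins with $j$ steps outside its core. Given everything up to the end of cell $\alpha$, a later event $\mathcal E_{\alpha'}$ therefore has probability at most $Cj^{-d/2}v\,\E[1+\Xi;g(\mathsf h)>0]$. Summed over $\alpha'$, this is at most $K^Ce^{-x}=o(1)$. Bonferroni's inequality concludes the proof.
\end{proof}

The next lemma combines two peaks into one, and uses no moment bound. Given a test of size $n$, let $\sT_{i,y}$ be its translate by $(in,y)$, for $y$ in the grid $2\lfloor\sqrt n/2\rfloor\Z^d$. Let $y_i$ be a grid point nearest to $X_{in}$. By \eqref{test} and the quantile coupling, we can construct under $\tilde\bbP_y$ i.i.d.\ variables $\sT_i^-\le\sT_{i,y_i}$. They take the value $a$ with probability $g(a)e^{-a}$, and $-\infty$ otherwise. Each $\sT_i^-$ is independent of everything up to time $in$, and of the increments of the walk after time $(i+1)n$.

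\begin{lemma}\label{amplify}
There is $c_0>0$ such that the following holds for large $x$. Given a test of size $n$, height $x$ and strength $A\in[1,x^3]$, there is a test of size at most $ne^{4x}$, height $x/10$ and strength in $[c_0A^2,A^2]$, whose profile is constant on its support.
\end{lemma}

\begin{proof}
Choose $z\in[2x,4x]$ such that $g*g$ gives mass at least $|g|_1^2/21$ to $[z,z+x/10]$. Let $t:=\lfloor z-3x/10\rfloor$ and $n':=\lceil e^t\rceil n$. Define
$$\sT^*:=\max\big(\sT_{i,y}+\sT_{i+l,y'}-\lfloor\log l\rfloor-t\big).$$
The maximum is over $0\le i<i+l<\lceil e^t\rceil$ with $l\le e^{x/2}$, and over grid points with $|y|\le C\sqrt{n'}$ and $|y'-y|\le C\sqrt{ln}$. There are $O(e^{b(t+h)})$ terms with $\lfloor\log l\rfloor=h$. By independence and a union bound,
$$\bbP(\sT^*\ge a)\le C\sum_{a'}(g*g)(a')\sum_{h\le a'-a-t}e^{b(t+h-a')}\le C|g|_1^2e^{-ba}.$$

For the size-biased estimate, let $a\in[x/10,x/5]$. Keep only those $l$ for which $a+t+\lfloor\log l\rfloor\in[z,z+x/10]$. They satisfy $e^{x/10}\le l\le e^{x/2}$. The events
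$$\mathcal E_{i,l}:=\{\sT_i^-+\sT_{i+l}^-=a+t+\lfloor\log l\rfloor\}$$
have probabilities summing to a quantity of order $|g|_1^2e^{-a}$.

This remains true if we also require $(y_i,y_{i+l})$ to satisfy the spatial constraints. Indeed, a displacement larger than $\sqrt{ln}$ during $[in,(i+1)n]$ has probability at most $Ce^{-cl}$, whose sum over $i$ and $l$ is of smaller order. It then suffices to require $|X_{in}|\le C'\sqrt{n'}$ and $|X_{(i+l)n}-X_{(i+1)n}|\le C'\sqrt{ln}$. By successive conditioning, these two requirements cost only a constant factor.

Given $\mathcal E_{i,l}$, the expected number of other events $\mathcal E_{i',l'}$ that occur is at most
$$Ce^{x/2}|g|_1e^{-x}+C|g|_1^2e^{-a}=o(1).$$
The first term counts the pairs sharing an index with $\{i,i+l\}$, and the second counts the disjoint pairs. Bonferroni's inequality gives $\tilde\bbP_y(\sT^*\ge a)\ge c|g|_1^2e^{-a}$ for even $y$ with $|y|\le\sqrt{n'}$.

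Cap $\sT^*$ at $\lfloor0.18x\rfloor$, and replace the values below $0.12x$ by $-\infty$. The result satisfies \eqref{test} up to constants, with profile $|g|_1^2\ind_{[0.12x,0.18x]}$.
\end{proof}

\subsection{The lower bound on $|\f|$}
Start from Lemma \ref{first} with $A=2/c_0$ and height $x_0=\eta/\sqrt u$. Apply Lemma \ref{amplify} until the strength exceeds the cube of the current height $x$. The strength grows doubly exponentially, so this takes $O(\log\log x_0)$ steps, and $x\to\infty$ as $u\downarrow0$.

Let $n$ be the size of the final test and $a$ the largest point of the support of its profile. Then $g_0:=g(a)$ lies between $x$ and a fixed power of $x$. Set $i_0:=\lceil e^ag_0^{-1/2}\rceil$ and $N:=i_0n$, so that
\begin{equation}\label{sizeN}
\log N\le(\fc+5\eta)/\sqrt u .
\end{equation}
Let $\mathcal E$ be the event that $\sT_{i,y}\ge a$ for some $0\le i<i_0$ and some grid point with $|y|\le g_0^{1/(8d)}\sqrt N$. Since $b\ge5/2$,
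$$\bbP(\mathcal E)\le Cg_0^{1/8}\,i_0^b\,g_0e^{-ba}\le Cg_0^{-1/8}.$$
Using the variables $\sT_i^-$ and Doob's inequality for $X$, we get for even $y$ with $|y|\le\sqrt N$
$$\tilde\bbP_y(\mathcal E^c)\le e^{-\sqrt{g_0}}+Cg_0^{-1/(4d)}.$$
Let $W_N^\nu$ be the partition function with an initial law $\nu$ supported on these points. By the Cauchy--Schwarz and Jensen inequalities,
$$\E\big[(W_N^\nu)^{1/2}\big]\le\bbP(\mathcal E)^{1/2}+\max_y\tilde\bbP_y(\mathcal E^c)^{1/2}=:\eps_u,\qquad\lim_{u\downarrow0}\eps_u=0 .$$

Tile $\Z^d$ by cubes of side $2\lfloor\sqrt N/2\rfloor$, indexed by $z\in\Z^d$, with the origin in cube $0$. Let $W_N^\nu(z)$ be the contribution of the paths ending in cube $z$. Taking suprema over laws on the even points of cube $0$, we have for small $u$
$$\sum_z\sup_\nu\E\big[W_N^\nu(z)^{1/2}\big]\le\sum_z\min\big(\eps_u,Ce^{-c|z|^2}\big)\le e^{-1}.$$
Decompose $W_{iN}$ according to the cubes visited at times $N,2N,\dots,iN$. Subadditivity of the square root and successive conditioning give $\E[W_{iN}^{1/2}]\le e^{-i}$. By Jensen's inequality, $\f(\beta_c+u)\le-2/N$. With \eqref{sizeN}, this yields
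$$\liminf_{u\downarrow0}\sqrt u\,\log|\f(\beta_c+u)|\ge-\fc-5\eta .$$
Since $\eta$ is arbitrary, Theorem \ref{main} is proved. \qed

\end{document}
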